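\documentclass[leqno]{report}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\def\END{\hfill$\square$\medskip}
\def\PF{\noindent{\bf Proof. }}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\title{THE STABLE MODULI SPACE OF GRAPHS IS CONTRACTIBLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Q_n$ be the moduli space of basepointed graphs of rank $n$, that is,
the quotient of the spine of auter space by $Aut(F_n)$. Jensen \cite{J1}
found that the integral homology of $Q_n$ does not stabilize. We
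determine the homotopy type of the limit: the union $Q_\infty$ of the
$Q_n$ is contractible. With rational coefficients this says that the
stable homology of $Aut(F_n)$ vanishes in positive degrees, a theorem of
Galatius \cite{G} of which we obtain an independent proof. The method is
to enlarge the moduli space by allowing edges to disappear, and then to
compare the result with a space of forests.

We also show that stability fails at each fixed odd prime $p$. For
$k\geq2$ and infinitely many $n$, the dimension of
$H_{4k}(Q_n;\Z)\otimes\Z/p$ is at least a positive constant times
$n^{2k-2}$. Finally, the number of stabilizations needed to kill a class
in $H_4(Q_n;\Z)$ is unbounded.
\end{abstract}

\tableofcontents

\chapter*{Preface}

The automorphism group $Aut(F_n)$ of a free group acts with finite
stabilizers on a contractible complex $X_n$, the spine of auter space.
This is the basepointed version, due to Hatcher and Vogtmann \cite{HV1},
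of a construction of Culler and Vogtmann \cite{CV}. The quotient $Q_n$ is
a finite complex whose points are basepointed metric graphs of rank $n$.
Finite subgroups have contractible fixed point sets \cite[Part III]{J1},
so $Q_n$ is the orbit space of the universal proper action and its
homotopy type is an invariant of the group. Attaching a loop at the
basepoint gives inclusions $Q_n\subset Q_{n+1}$, and we write $Q_\infty$
for the union.

Hatcher and Vogtmann \cite{HV1} proved that the integral homology of
$Aut(F_n)$ stabilizes in a linear range. Galatius \cite{G} identified the
stable groups: the inclusion of the symmetric group induces an isomorphism
$$H_i(\Sigma_n;\Z)\cong H_i(Aut(F_n);\Z)\quad\hbox{for } n>2i+1.$$
Since $Q_n$ and $Aut(F_n)$ have the same rational homology, $Q_\infty$ is
rationally acyclic. The individual spaces are far from acyclic; see
\cite{HV2,GVW} for calculations in low rank, and \cite{BV} for the growth
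of the Euler characteristic of the moduli space without basepoints.

Over the integers the space and the group behave differently. Jensen
\cite{J1,J2} proved that $H^5(Q_{2p-1};\Z)$ has $p$-torsion for all large
primes $p$, so that $H^5(Q_n;\Z)$ does not stabilize. Together with
\cite{G}, his argument applies to each $H^{4k+1}$. He obtained a similar
result without basepoints from calculations of Glover and Mislin
\cite{GM}. This leaves two questions. Does any of the torsion survive to
$Q_\infty$? And since the prime grows with the rank in Jensen's examples,
is stability restored when the prime is fixed? The theorem of Galatius
does not decide either question, because the difference between $Q_n$ and
$BAut(F_n)$ involves all the finite groups that act on graphs.

Our main result answers the first question.

\medskip
\noindent{\bf Theorem A.} {\sl The space $Q_\infty$ is contractible. Thus
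for every $n$ there is an $N$ such that the inclusion $Q_n\to Q_N$ is
null-homotopic, and every class in $H_i(Q_n;\Z)$, $i>0$, dies after
finitely many stabilizations.}
\medskip

The second question has a negative answer at every odd prime. For an odd
prime power $q$, let $r(q,k)$ be the number of free orbits of the cyclic
group $(\Z/q)^\times/\{\pm1\}$ acting by translation on its own subsets of
cardinality $2k-1$. Then $r(q,1)=1$, and for fixed $k$
$$r(q,k)\sim\frac{(\varphi(q)/2)^{2k-2}}{(2k-1)!}\quad\hbox{as } q\to\infty,$$
where $\varphi$ is Euler's function.

\medskip
\noindent{\bf Theorem B.} {\sl Let $q\geq5$ be a power of an odd prime
$p$, let $k\geq1$, and set $n=2kq-1$. If $k=1$, assume $p\neq3$. Then there
is a surjection
$$H_{4k}(Q_n;\Z)\longrightarrow(\Z/p)^{r(q,k)}.$$
If $q=p$, it factors through $H_{4k}(Q_N;\Z)$ for $n\leq N\leq n+p-2$.}
\medskip

For $k=1$ and $q=p$ this recovers Jensen's torsion, and shows that
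$Q_{2p-1}\to Q_{3p-3}$ is not null-homotopic. We do not obtain an explicit
upper bound for $N$ in Theorem A, nor a version of Theorem B for $p=2$.

Part I proves Theorem A. It uses neither \cite{G} nor homological
stability, but it borrows ideas from several places. Reducing a moduli
space of graphs to local data, which are trees, is the guiding idea of
\cite{G}. The passage to graphs with disappearing edges is modelled on
Waldhausen's use of additivity in his fibration theorem \cite{Wa}.
Replacing a commutative monoid by a chain complex goes back to Dold and
Thom \cite{DT}, and the treatment of leaves in Chapter 4 is an integral
form of the usual removal of univalent vertices from graph complexes (see
\cite{Wi}). The step that depends on working with the orbit space is
Proposition \ref{slide}.

Part II proves Theorem B. It follows Jensen's plan of comparing the
equivariant spectral sequence with the stable homology of the group, and it
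does use \cite{G}. Homology has integer coefficients unless others are
shown, and $I=[0,1]$.

\part{Contractibility of the stable moduli space}

\chapter{Spaces of graphs}

Graphs are finite, and loops and multiple edges are allowed. Vertices of
valence one and two are also allowed, and they are part of the structure
of the graph. The basepoint is a vertex, written $*$. A set of edges is a
\emph{forest} if it contains no cycle. A connected basepointed graph is
\emph{admissible} if it has no separating edge and each vertex other than
$*$ has valence at least three.

\begin{defn}[$M$ and $M(H)$]
For a connected basepointed graph $\Gamma$, let
$\Lambda(\Gamma)\subset[0,\infty)^{E(\Gamma)}$ be the set of length
functions whose zero set is a forest. Let $M$ be the quotient of
$\coprod_\Gamma\Lambda(\Gamma)$ by isomorphisms and by collapsing edges of
length zero, and let $M_n\subset M$ be the part of rank $n$. For a finite
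set $H$, define $M(H)$ in the same way from graphs equipped with a function
$v\colon H\to V(\Gamma)$.
\end{defn}

The symmetric group of $H$ acts on $M(H)$. We regard $M$ as the subspace of
$M(H)$ on which $v(h)=*$ for all $h$. On all of these spaces, $\sigma$
denotes the map that attaches a loop of length $1$ at the basepoint.

The graphs with at most $e$ edges form a closed subspace of $M(H)$. It is
the image of finitely many $\Lambda(\Gamma)$ under a closed map with finite
fibres, and $M(H)$ has the weak topology with respect to these subspaces.
Hence a compact set $K\subset M(H)$ is a quotient of finitely many compact
sets $\tilde K\subset\Lambda(\Gamma)$, and continuity of a homotopy defined
on $K$ can be checked on the sets $\tilde K\times I$.

We recall what we need about the spine from \cite{HV1,HV2,SV}. An orbit of
$r$-simplices of $X_n$ is an isomorphism class of chains
$$\Gamma_0\to\Gamma_1\to\cdots\to\Gamma_r$$
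of nontrivial forest collapses between admissible graphs of rank $n$. We
call $\Gamma_0$ the \emph{top graph}, and write
$\Phi_1\subset\cdots\subset\Phi_r$ for the forests in $\Gamma_0$ that are
collapsed. The stabilizer of the simplex fixes it pointwise, and is the
group of automorphisms of $\Gamma_0$ preserving $*$ and each $\Phi_a$. Send
the $a$th vertex to the length function that is $0$ on $\Phi_a$ and $1$
elsewhere (with $\Phi_0$ empty), and extend linearly. This identifies
$Q_n$ with the set of admissible graphs in $M_n$ whose edges have length at
most $1$ and whose edges of length less than $1$ form a forest. It is a
deformation retract of the space $M_n^{ad}$ of all admissible graphs in
$M_n$, and the inclusion $Q_n\to Q_{n+1}$ is the restriction of $\sigma$.

\begin{lemma}\label{retract}
The map $H_*(Q_n)\to H_*(M_n)$ is injective.
\end{lemma}

\PF Collapse all separating edges, and then erase the vertices of valence
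two other than $*$, adding lengths. This operation is linear on each
$\Lambda(\Gamma)$ and is compatible with collapsing edges of length zero.
So it is a retraction of $M_n$ onto $M_n^{ad}$. \END

\chapter{Moving marked points to the basepoint}

Let $D$ be a finite multiset of points in a metric graph $\Gamma$. We form
$\Gamma[D]$ by subdividing $\Gamma$ at these points and joining each of
them to $*$ by a new edge of length $1$, which we call a \emph{strut}. If
$D$ consists of $N$ copies of $*$, then $\Gamma[D]=\sigma^N\Gamma$.

\begin{prop}\label{slide}
Let $K\subset M(H)$ be compact and invariant under the symmetric group of
$H$. For some $N$, the map $\sigma^N\colon K\to M(H)$ is equivariantly
homotopic to a map into the subspace $M$.
\end{prop}

\PF Choose $R$ larger than the total length of each graph in $K$, and put
$$\psi(x)=\max\{0,\min\{x,2R-x\}\}.$$
Thus $\psi(x)=x$ for $0\leq x\leq R$ and $\psi(x)=0$ for $x\geq2R$. For a
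point $(\Gamma,\ell,v)$ of $K$, let $\Pi$ be the set of pairs $(h,\gamma)$
in which $h\in H$ and $\gamma$ is a reduced edge path from $*$ to $v(h)$
with $\ell(\gamma)<2R$. Reduced paths correspond to homotopy classes of
paths, so $\Pi$ does not change when a forest of length zero is collapsed.

On a compact set $\tilde K\subset\Lambda(\Gamma)$ every cycle has length at
least some $\epsilon>0$. A reduced path with $|V(\Gamma)|$ edges contains a
cycle, so one with $m|V(\Gamma)|$ edges has length at least $m\epsilon$.
Hence all the sets $\Pi$ that occur on $\tilde K$ lie in one finite set
$\tilde\Pi$. In particular we can choose $N$ with $|\Pi|\leq N$ on $K$. The
homotopy has two stages.

\begin{enumerate}
\item For $s\in I$, let $D_s$ contain, for each $(h,\gamma)\in\Pi$, the
point at distance $s\,\psi(\ell(\gamma))$ along $\gamma$. Add $N-|\Pi|$
copies of $*$. The first stage is $s\mapsto(\Gamma[D_s],v)$. It begins at
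$\sigma^N$.

To check continuity, let $\Pi'\subset\tilde\Pi$ have at most $N$ elements,
and consider the closed subset of $\tilde K$ on which $\ell(\gamma)\geq2R$
for all pairs outside $\Pi'$. Finitely many such subsets cover $\tilde K$.
On each of them we may use $\Pi'$ in place of $\Pi$, because the additional
pairs contribute copies of $*$. Now specify which edge of $\gamma$ contains
each moving point, and the order of the moving points along each edge of
$\Gamma$. These are finitely many closed conditions on $(\ell,s)$. Once
they are fixed, $\Gamma[D_s]$ is a fixed combinatorial graph with
continuously varying lengths. Its edges of length zero form a forest, since
subdivision does not change the length of a cycle and struts have length
$1$.

\item For each $h$, a shortest path from $*$ to $v(h)$ has length less than
$R$, and so it contributes the point $v(h)$ to $D_1$. We can therefore
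assign to each $h$ a strut of $\Gamma[D_1]$ ending at $v(h)$, with
different struts for different $h$. The second stage moves each marked
point at unit speed along its strut to $*$. The strut is subdivided at the
moving point, and the vertices of $\Gamma[D_1]$ are all retained.

Struts ending at the same vertex can be permuted by automorphisms of the
metric graph $\Gamma[D_1]$. Hence the resulting path in $M(H)$ does not
depend on the assignment. To check continuity, refine the cover used in the
first stage by choosing for each $h$ a pair $(h,\gamma_h)\in\Pi'$ and
imposing the closed conditions $\ell(\gamma_h)\leq R$. On such a set we
assign to $h$ the strut indexed by $(h,\gamma_h)$, and again we have a
fixed graph with continuously varying lengths.
\end{enumerate}

Both stages commute with permutations of $H$, and at the end every marked
point is at $*$. \END

\begin{remark}
The assignment of struts in the second stage usually cannot be made
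invariant under the automorphisms of the marked graph. The homotopy exists
because a point of $M(H)$ is only an isomorphism class.
\end{remark}

\chapter{Graphs with disappearing edges}

We enlarge $M$ by allowing a connected graph to carry some extra edges.
Each extra edge has a parameter $u\in I$. At $u=0$ it becomes an ordinary
edge of length $1$, and at $u=1$ it is discarded.

\begin{defn}[$M^+$]
Let $H_j=\{1,\ldots,j\}\times\{+,-\}$. The group $W_j=\Z/2\wr\Sigma_j$ acts
on $H_j$, and it acts on $I^j$ through $\Sigma_j$. Put $M^{(0)}=M$, and
form $M^{(j)}$ by attaching $M(H_j)\times_{W_j}I^j$ to $M^{(j-1)}$ along
$M(H_j)\times_{W_j}\partial I^j$. On the face $u_a=0$, the attaching map
joins $v(a,+)$ to $v(a,-)$ by an edge of length $1$ and forgets these two
marks. On the face $u_a=1$ it only forgets them. Let $M^+$ be the union of
the $M^{(j)}$.
\end{defn}

The map $\sigma$ extends to $M^+$ and preserves each $M^{(j)}$, so the
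homology groups below are $\Z[\sigma]$-modules.

\begin{prop}\label{plus}
If $x\in H_i(M_n)$ maps to zero in $H_i(M^+)$, then $\sigma^Nx=0$ in
$H_i(M_{n+N})$ for some $N$.
\end{prop}

\PF By excision,
$$H_*(M^{(j)},M^{(j-1)})\cong H_*\bigl(M(H_j)\times_{W_j}(I^j,\partial I^j)\bigr).$$
A class in this group is supported on $K\times_{W_j}I^j$ for some compact
invariant set $K$. By Proposition \ref{slide}, its image under a power of
$\sigma$ comes from the homology of
$$M\times(I^j/\Sigma_j,\ \partial I^j/\Sigma_j).$$
Here $I^j/\Sigma_j$ is the simplex $0\leq u_1\leq\cdots\leq u_j\leq1$, and
$\partial I^j/\Sigma_j$ is the union of its two facets $u_1=0$ and $u_j=1$.
For $j\geq2$ this union is contractible, so the relative homology is zero.
Therefore
$$H_*(M^{(1)})[\sigma^{-1}]\cong H_*(M^+)[\sigma^{-1}].$$

Put $E=M(H_1)/W_1$. The pair $(M^{(1)},M)$ gives an exact sequence
$$H_i(E)\xrightarrow{\ \alpha-\beta\ }H_i(M)\longrightarrow H_i(M^{(1)}),$$
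where $\alpha$ joins the two marked points and $\beta$ forgets them. The
inclusion $M\to E$ is split by $\beta$. By Proposition \ref{slide} it is
also surjective on homology once $\sigma$ is inverted. On $M\subset E$ we
have $\alpha=\sigma$ and $\beta=1$. Hence the cokernel of $\sigma-1$ on
$H_i(M)[\sigma^{-1}]$ injects into $H_i(M^+)[\sigma^{-1}]$. Since
$H_i(M)=\bigoplus_nH_i(M_n)$, this cokernel is the direct limit of the
groups $H_i(M_n)$ under $\sigma$. \END

The next space plays the part of a spine for $M^+$.

\begin{defn}[$P$ and $\cF$]
Let $P$ be the space of basepointed graphs with a function $t$ from the
edges to $[0,2]$ such that
\begin{itemize}
\item the edges with $t<1$ form a forest, and
\item the edges with $t\leq1$ connect all of the vertices.
\end{itemize}
Isomorphic graphs are identified, an edge with $t=0$ is collapsed, and an
edge with $t=2$ is deleted.

Let $\cF$ be the space of basepointed graphs without cycles, not
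necessarily connected, with a function $t$ from the edges to $[0,1]$.
Isomorphic graphs are identified, an edge with $t=0$ is collapsed, and an
edge with $t=1$ is deleted.
\end{defn}

Deleting an edge never removes a vertex. Both spaces are quotients of
disjoint unions of unit cubes, and the standard triangulation of the cubes
makes them CW-complexes. There is a map $P\to M^+$ which regards the edges
with $t\leq1$ as ordinary edges of length $t$ and the others as extra edges
with $u=t-1$. The map $Q_n\to M_n\to M^+$ factors through $P$.

\begin{prop}\label{forget}
The map $\pi\colon P\to\cF$ that deletes all edges with $t\geq1$ is an
isomorphism on homology.
\end{prop}

\PF For a basepointed forest $\Phi$, let $C(\Phi)$ be the space of finite
multisets of additional edges between vertices of $\Phi$, each with a
parameter $t\in[1,2]$, such that $\Phi$ together with those having $t=1$ is
connected. As before, edges with $t=2$ are discarded.

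This space is $Aut(\Phi)$-equivariantly contractible. First introduce one
new edge from $*$ to each other vertex, and lower the parameters of the new
edges from $2$ to $1$. The graph is now connected without the old edges, so
we can raise their parameters to $2$.

Let $\cF_j\subset\cF$ consist of the forests with at most $j$ edges. It is
obtained from $\cF_{j-1}$ by attaching the pairs
$$(I^{E(\Phi)},\partial I^{E(\Phi)})/Aut(\Phi),$$
one for each isomorphism class of $\Phi$ with $j$ edges. In the same way
$\pi^{-1}\cF_j$ is obtained from $\pi^{-1}\cF_{j-1}$ by attaching the pairs
$$\bigl((I^{E(\Phi)},\partial I^{E(\Phi)})\times C(\Phi)\bigr)/Aut(\Phi).$$
The map $\pi$ is induced by the projections between these pairs, which are
homotopy equivalences. The result follows by induction on $j$ and passage
to the limit. \END

\chapter{The space of forests is contractible}

In this chapter we work simplicially. Let $\Delta$ be the simplicial
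$1$-simplex, with constant simplices $0$ and $1$ in each degree. Then $\cF$
is the realization of a simplicial set, also written $\cF$. Its
$k$-simplices are the isomorphism classes of basepointed forests with edges
labelled by nonconstant $k$-simplices of $\Delta$. A simplicial operator
acts on the labels, after which edges labelled $0$ are collapsed and edges
labelled $1$ are deleted.

Define $\cU$ in the same way using forests without a basepoint, including
the empty forest. Under disjoint union, $\cU$ is in each degree the free
commutative monoid on the labelled trees. Let $\cK$ be its group
completion, formed degree by degree. This is the simplicial abelian group
with basis the isomorphism classes of labelled trees, in which a tree that
falls apart is replaced by the sum of its components. Its homotopy groups
are the homology groups of the associated chain complex. We will show that
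they vanish.

The \emph{excess} of a forest is $\sum_w\max\{|w|-2,0\}$, where $|w|$ is the
valence of the vertex $w$. Neither deleting nor collapsing an edge
increases it. So the trees of excess at most $e$ span a subcomplex
$\cK_e\subset\cK$.

\begin{lemma}\label{branched}
For $e\geq1$ the complex $\cK_e/\cK_{e-1}$ is acyclic.
\end{lemma}

\PF A tree of excess $e$ has $m=e+2$ leaves. Call the path from a leaf to
the nearest vertex of valence at least three an \emph{antenna}, and call
what remains when the antennas are removed the \emph{core}.

Apply a simplicial operator to such a tree. If an edge of the core is
deleted, then every component has excess less than $e$, since each side of
that edge contains a vertex of valence at least three. The excess also
drops if no edge of some antenna remains attached to the core. In all other
cases the component of the core has excess $e$, its core and antennas come
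from the old ones, and the other components are paths.

Let $\cA$ be the simplicial set of finite words in the nonconstant simplices
of $\Delta$, based at the empty word. After an operator is applied to the
letters, the letters $0$ are dropped and the word is cut off just before
its first letter $1$. A word records an antenna, read outward from the
core. Let $Z$ be the based simplicial set whose nonbase simplices are the
isomorphism classes of labelled cores with $m$ numbered positions for
antennas. An operator that deletes an edge sends a core to the basepoint.
The previous paragraph shows that $\cK_e/\cK_{e-1}$ is the reduced chain
complex of
$$(Z\wedge\cA^{\wedge m})/\Sigma_m.$$

Putting a letter in front of a word defines a map
$\Delta\times\cA\to\cA$ which is the identity at $0$ and constant at $1$.
So the CW-complex $|\cA|$ is contractible, and it therefore has a
contraction that fixes the basepoint. Using this contraction on all $m$
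factors at once contracts the displayed space. \END

\begin{lemma}\label{paths}
The complex $\cK_0$ is acyclic.
\end{lemma}

\PF Trees of excess zero are paths, including the single vertex. Let $\cL$
be the corresponding complex of oriented paths. Its basis consists of the
finite words in nonconstant simplices of $\Delta$, including the empty
word. A letter $0$ is dropped, and a letter $1$ breaks a word into a sum of
two words. If $\iota$ denotes reversal, then $\cK_0=\cL/(1-\iota)\cL$.

Filter $\cL$ by word length. The $j$th quotient is the reduced chain
complex of the $j$-sphere $(\Delta/\partial\Delta)^{\wedge j}$, so the
homology of $\cL$ is that of a complex with one copy of $\Z$ in each degree
$j\geq0$. We read off the differential from the faces of the $j$-cube. Each
face $t_a=0$ maps to the generator in degree $j-1$. For $j\geq2$, a face
$t_a=1$ does so if $a=1$ or $a=j$, and otherwise it lands in filtration
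$j-2$. For $j=1$ the face $t_1=1$ gives twice the generator. So in every
case the differential leaving degree $j\geq1$ is multiplication by
$$1+(-1)^{j-1}-\sum_{a=1}^j(-1)^{a-1},$$
which is $1$ for odd $j$ and $0$ for even $j$. Hence $\cL$ is acyclic. It
follows that $\cK_0$ is acyclic over any field of characteristic other
than $2$.

Now tensor everything with $\F_2$. The pieces of a palindrome cancel in
pairs in $\cK_0$, except for the middle piece if there is one. So the
palindromes span a subcomplex $S\subset\cK_0$. Filter $S$ by the integer
part $b$ of half the length. The $b$th quotient is the reduced chain
complex of $(\Delta/\partial\Delta)^{\wedge b}\wedge\Delta$. The last factor
is based at $1$, and records the middle letter, which is $0$ when the
length is even. This factor is contractible, so $S$ is acyclic. With
$T=(1+\iota)\cL$ we have the exact sequences of Smith theory,
$$0\to T\to\cL\to\cK_0\to0,\qquad
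0\to S\to\cK_0\xrightarrow{\ 1+\iota\ }T\to0.$$
They give $H_i(\cK_0)\cong H_{i-1}(T)\cong H_{i-1}(\cK_0)$ for all $i$, and
so these groups are zero.

Thus the free complex $\cK_0$ is acyclic over every field, and therefore
over $\Z$. \END

\begin{prop}\label{forests}
The space $\cF$ is contractible.
\end{prop}

\PF First, $\cF$ is connected. Any forest can be moved to one with no
edges, and an isolated vertex can then be joined to $*$ by an edge whose
parameter falls from $1$ to $0$.

Under wedge sum at the basepoint, $\cF$ is a simplicial commutative monoid.
It is free in each degree, on the forests that are connected and nonempty
after removing the point $*$. Let $\cF^{gp}$ be its degreewise group
completion. A free commutative monoid and its group completion have
equivalent classifying spaces, so $B\cF\to B\cF^{gp}$ is a weak
equivalence. Both monoids are connected, so taking loop spaces shows that
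$\cF\to\cF^{gp}$ is a weak equivalence.

Join a new basepoint to the old one by an edge whose parameter rises from
$0$ to $1$. This is a homotopy from the identity of $\cF$ to a composite
$\cF\to\cU\to\cF$, in which the first map forgets the basepoint and the
second adds an isolated basepoint. The second map is a homomorphism, so
$\cU\to\cF\to\cF^{gp}$ factors through $\cK$. By Lemmas \ref{branched} and
\ref{paths}, the space $\cK$ is contractible. Hence the weak equivalence
$\cF\to\cF^{gp}$ is null-homotopic. \END

\begin{thm}[Theorem A]\label{main}
The space $Q_\infty$ is contractible.
\end{thm}

\PF Let $x\in H_i(Q_n)$ with $i>0$. By Propositions \ref{forget} and
\ref{forests} we have $H_i(P)=0$, so $x$ maps to zero in $H_i(M^+)$. By
Proposition \ref{plus} it maps to zero in some $H_i(M_N)$, and by Lemma
\ref{retract} it is already zero in $H_i(Q_N)$. Thus $Q_\infty$ is acyclic.

The group $Aut(F_n)$ is generated by the signed permutations of a basis and
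the involution $x_1\mapsto x_2^{-1}x_1$, $x_2\mapsto x_2^{-1}$, since
together these give the Nielsen generators. Elements of finite order have
fixed points in $X_n$ \cite[Part III]{J1}. By Armstrong's theorem \cite{A},
$\pi_1(Q_n)$ is the quotient of $Aut(F_n)$ by the subgroup generated by the
elements with fixed points, so it is trivial. Hence $Q_\infty$ is a simply
connected acyclic CW-complex, and it is contractible. Since $Q_n$ is
compact, a null-homotopy of $Q_n\to Q_\infty$ lies in some $Q_N$. \END

\begin{cor}[Galatius]
For $i>0$, the direct limit of the groups $H_i(Aut(F_n);\Q)$ is zero.
\end{cor}

\part{Torsion at a fixed prime}

\chapter{The equivariant spectral sequence}

Let $Y$ be a $G$-CW-complex. Write $h_*(Y)$ for the reduced homology of the
mapping cone of $EG\times_GY\to Y/G$. For a single orbit we have
$h_s(G/K)=\tilde H_{s-1}(K)$. The skeletal filtration gives a spectral
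sequence (compare \cite[Chapter VII]{B})
\begin{equation}\label{ss}
E^1_{r,s}=\bigoplus_{[\epsilon]}\tilde H_{s-1}(stab(\epsilon))
\Rightarrow h_{r+s}(Y),
\end{equation}
where $[\epsilon]$ runs over the orbits of $r$-cells. It is natural in the
pair $(G,Y)$. The rows $s\leq1$ vanish, so there is an edge homomorphism
$h_{r+2}(Y)\to E^2_{r,2}$.

Take $G=Aut(F_N)$ and $Y=X_N$. By an \emph{$r$-cocycle} we mean a
conjugation invariant family of homomorphisms
$\xi(\epsilon,-)\colon stab(\epsilon)\to\Z/p$, one for each $r$-simplex
$\epsilon$, such that
\begin{equation}\label{cocycle}
\sum_a(-1)^a\,\xi(\partial_a\eta,g)=0
\end{equation}
for every $(r+1)$-simplex $\eta$ and every $g\in stab(\eta)$. This is a
homomorphism $E^1_{r,2}\to\Z/p$ that vanishes on boundaries. It therefore
defines homomorphisms
$$H_{r+2}(Q_N)\longrightarrow h_{r+2}(X_N)\longrightarrow\Z/p.$$

\begin{lemma}\label{lift}
Let $r>0$ and $N>2r+3$, and let $\xi_1,\ldots,\xi_m$ be $r$-cocycles. If
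the map $h_{r+2}(X_N)\to(\Z/p)^m$ which they define is onto, then so is the
map $H_{r+2}(Q_N)\to(\Z/p)^m$.
\end{lemma}

\PF Consider the exact sequence
$$H_{r+2}(Q_N)\to h_{r+2}(X_N)\to H_{r+1}(G).$$
Let $K$ be the stabilizer of the standard rose. It contains $\Sigma_N$, so
by the theorem of Galatius quoted in the Preface,
$h_{r+2}(G/K)=H_{r+1}(K)$ maps onto $H_{r+1}(G)$. Hence $h_{r+2}(X_N)$ is
the sum of the images of $H_{r+2}(Q_N)$ and $h_{r+2}(G/K)$. The second image
lies in filtration $0<r$, and so the edge homomorphism kills it. \END

\chapter{Graphs with cyclic symmetry}

From now on $q\geq5$ is a power of an odd prime $p$, $c=2k-1$, and
$n=(c+1)q-1$. Let $\Theta$ be the graph with two vertices $*$ and $w$ and
with $q$ edges from $*$ to $w$. We call these edges \emph{strands} and index
them by $\Z/q$.

Let $d=(d_1,\ldots,d_c)$ be a tuple of units of $\Z/q$ with $d_1=1$.
Subdivide strand $i$ by vertices $(1,i),\ldots,(2c,i)$, in order from $*$.
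This divides the edges into sets $s_0,\ldots,s_{2c}$ of $q$ edges each,
again in order from $*$. For $1\leq b\leq c$ and $i\in\Z/q$, add a
\emph{chord} from $(2b-1,i)$ to $(2b,i+d_b)$. The result is an admissible
graph $\Gamma(d)$ of rank $n$. For $c=1$ and $q=p$ it is the graph
$\Upsilon^2_{2p-1}$ of \cite{J1}.

Let $\delta(d)$ be the chain obtained from $\Gamma(d)$ by collapsing
$s_1,s_2,\ldots,s_{2c}$ in turn. An automorphism of this chain is a
permutation of the strands commuting with $i\mapsto i+1$. So it is a
rotation $i\mapsto i+a$, and we call $a\bmod p$ its \emph{rotation number}.

Suppose that $g$ has order $q$ and fixes a simplex $\epsilon$ of $X_N$. In
each graph of $\epsilon$, collapse each component of the fixed set of
$g^{q/p}$ to a point, and call the resulting chain $\epsilon/g$. We claim
that its maps are again forest collapses, possibly trivial ones. An
automorphism of odd order of a tree fixes a vertex, so the fixed set in the
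top graph maps onto the fixed set in each later graph. Moreover, a reduced
path between two fixed vertices of an invariant forest is fixed. Therefore
collapsing the components of the fixed set creates no cycle in an invariant
forest, and this proves the claim. The group $\langle g\rangle$ acts freely
on the edges of the graphs in $\epsilon/g$.

\begin{defn}[$\xi_d$]
Let $\epsilon$ be a $2c$-simplex of $X_N$ and let $g\in stab(\epsilon)$ have
order a power of $p$. If $g$ has order $q$ and
$\epsilon/g\cong\delta(d)$, let $\xi_d(\epsilon,g)$ be the rotation number
of $g$ on $\delta(d)$. Otherwise let $\xi_d(\epsilon,g)=0$.
\end{defn}

The choice of isomorphism does not matter, since the automorphism group of
$\delta(d)$ is abelian.

\begin{lemma}\label{hom}
Suppose that $N=n$, or that $q=p$ and $n\leq N\leq n+p-2$. Then
$\xi_d(\epsilon,-)$ extends uniquely to a homomorphism
$stab(\epsilon)\to\Z/p$.
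\end{lemma}

\PF A homomorphism from a finite group to $\Z/p$ is determined by its
values on elements of $p$-power order, so only existence is in question. We
may assume that $\epsilon/g\cong\delta(d)$ for some $g$ of order $q$. Then
$g$ generates the rotations of $\delta(d)$, and so the fixed set of
$g^{q/p}$ in the top graph $\Gamma_0$ has two components. They are the
preimages $B_*$ and $B_w$ of $*$ and $w$, and their ranks add up to $N-n$.
The $q$ edges leaving either component form one $\langle g\rangle$-orbit.

\begin{enumerate}
\item Suppose $N=n$, so that $B_*$ and $B_w$ are trees. Root $B_*$ at the
basepoint and $B_w$ at a vertex fixed by $g$. By admissibility, each leaf
other than the root meets an edge leaving the tree. So each tree is the
union of one $\langle g\rangle$-orbit of geodesics from its root, and these
end where the edges leave. It follows that the vertices of $\Gamma_0$ at any
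given distance from the basepoint form one orbit. The orbits with $q$
elements are exactly those outside $B_*\cup B_w$.

Hence every element of $stab(\epsilon)$ preserves $B_*$ and $B_w$, and
induces an automorphism of $\delta(d)$. It is determined by that
automorphism, because the two trees are spanned by the basepoint and the
ends of the edges leaving them. Thus $stab(\epsilon)=\langle g\rangle$. The
elements of order less than $q$ have rotation number $0$, so
$\xi_d(\epsilon,-)$ is the rotation number on the whole group.

\item Suppose $q=p$ and $N-n\leq p-2$. Now $g$ fixes $B_*$ and $B_w$
pointwise, so $\Gamma_0$ is $\Gamma(d)$ with these two graphs wedged on at
$*$ and $w$. The subgraph $\Gamma(d)$ has no cut vertex, and it is the only
block of $\Gamma_0$ of rank greater than $p-2$. So $stab(\epsilon)$ preserves
it and fixes its vertex nearest the basepoint. This gives
$stab(\epsilon)=\langle g\rangle\times L$, where $L$ fixes $\Gamma(d)$
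pointwise.

An element of order $p$ in $L$ would act trivially on $H_1(B_*)$ and
$H_1(B_w)$, whose ranks are less than $p-1$. It would then act trivially on
$H_1(\Gamma_0)$. This is impossible, because the kernel of
$Aut(F_N)\to GL_N(\Z)$ is torsion free \cite{BT}. So the elements of
$p$-power order are the powers of $g$, and the rotation number of the first
coordinate is the required homomorphism. \END
\end{enumerate}

\begin{lemma}\label{closed}
Under the hypotheses of Lemma \ref{hom}, $\xi_d$ is a $2c$-cocycle. The
cocycle $\xi_d$ on $X_N$ restricts to the cocycle $\xi_d$ on $X_n$.
\end{lemma}

\PF The last statement holds because loops added at the basepoint lie in
the fixed set. Conjugation invariance is clear. It is enough to check
(\ref{cocycle}) when $g$ has order $q$ and some face of $\eta/g$ is
isomorphic to $\delta(d)$.

We claim that some collapse in $\eta/g$ is trivial. If not, then $\delta(d)$
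has been properly lengthened by one $g$-invariant step. This cannot happen
in the middle of the chain, since each step of $\delta(d)$ collapses a
single orbit. It cannot happen at the bottom, where each orbit of edges
contains a cycle. So suppose that a graph of $\eta/g$ collapses
nontrivially to $\Gamma(d)$. Its vertices that are not fixed by $g^{q/p}$
have valence at least three. Hence the preimage of each trivalent vertex
$(a,i)$ is a point, and the preimage of $*$ or of $w$ is a nontrivial tree.
The action on the edges of this tree is free, so $g^{q/p}$ fixes just one of
its vertices, and it has a free orbit of leaves. Each of these leaves meets
at least two edges leaving the tree. This is a contradiction, since only
$q$ edges leave it.

The two faces that omit an end of a trivial collapse are equal in $\eta/g$,
and their contributions to (\ref{cocycle}) cancel. Every other face still
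contains a trivial collapse, and so contributes zero. \END

\chapter{The $p$-primary homology never stabilizes}

We now construct classes on which to evaluate the cocycles $\xi_d$. Identify
each strand of $\Theta$ with $I$, and call this coordinate the
\emph{height}. Let $g$ be the rotation $i\mapsto i+1$. Given
$z\in\Theta^{2c}$, form a graph $\Gamma_z$ by adding to $\Theta$ a chord
from $g^iz_{2b-1}$ to $g^iz_{2b}$ for each $b$ and $i$. The heights of the
$z_a$ cut each strand into $2c+1$ segments, some of which may have length
zero. Rescale so that the longest segments have length $1$, and give the
chords length $1$. Then $\Gamma_z$ is a point of $Q_n$, and $g$ acts on this
graph.

Let $T$ be the universal cover of $\Theta$. A point of $T^{2c}$ provides
paths from $*$ to the $z_a$. Sliding the ends of the chords back along these
paths and their translates gives a $g$-equivariant homotopy equivalence from
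$\Gamma_z$ to $\Gamma_{(*,\ldots,*)}$, and hence a marking of $\Gamma_z$. We
obtain a homomorphism
$$\pi_1(\Theta)^{2c}\times\langle g\rangle\to Aut(F_n)$$
and an equivariant map $T^{2c}\to X_n$, where $g$ acts trivially on $T^{2c}$.
This map is cellular if we triangulate each cube first by the order of the
heights and then by the order of the lengths of the segments.

For the action on $T^{2c}$ we have
$h_*=H_*(\Theta^{2c})\otimes\tilde H_{*-1}(\langle g\rangle)$. So for
$y\in H_{2c}(\Theta^{2c})$, the class $y\otimes g$ has an image
$[y]\in h_{2c+2}(X_n)$. The number $\xi_d[y]$ is the sum of the
$\xi_d(\epsilon,g)$ over the simplices $\epsilon$ of the cycle $y$, taken
with their coefficients.

Identify $H_1(\Theta)$ with the augmentation ideal $J$ of the group ring of
$\Z/q$, whose elements we regard as functions on $\Z/q$. Let $\rho$ be the
linear map from $J\otimes J$ to odd functions $\Z/q\to\Z/p$ given by
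$$\rho(f\otimes f')(x)=\sum_if(i)\bigl(f'(i+x)-f'(i-x)\bigr).$$

\begin{lemma}\label{pairing}
Let $y=y_1\otimes\cdots\otimes y_c$ with $y_b\in J\otimes J$, and put
$\alpha_b=\rho(y_b)$. Then, with a sign that depends only on $c$,
$$\xi_d[y]=\pm\sum_{u\in(\Z/q)^\times}u^{-1}\sum_{\tau\in\Sigma_c}\
\prod_{b=1}^c\alpha_{\tau(b)}(ud_b).$$
\end{lemma}

\PF Consider a top simplex $\epsilon$ in the cube where $z_a$ lies on
strand $i_a$. The only points fixed by $g^{q/p}$ are $*$ and $w$, so
$\epsilon/g=\epsilon$. In $\delta(d)$, the strands are made up of the
collapsed edges and the edges at $*$, and the latter are not collapsed. So
$\epsilon\cong\delta(d)$ exactly when the following three conditions hold.
\begin{itemize}
\item The segments other than the lowest are collapsed in order of height.
\item The two ends of each chord are adjacent in the order of heights.
\item For some unit $u$ and all $b$, the $b$th orbit of chords from the
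bottom shifts the strand index by $ud_b$ from its lower to its upper end.
\end{itemize}
The isomorphism then multiplies differences of indices by $u^{-1}$, so $g$
has rotation number $u^{-1}$.

Up to a fixed sign, the orientation of $\epsilon$ in the cube is the sign of
the permutation that sorts the heights. Reordering the pairs
$(z_{2b-1},z_{2b})$ is an even permutation, and gives the sum over $\tau$.
Exchanging the two members of a pair is odd, and gives the second term in
the definition of $\rho$. Summing over the indices $i_a$ yields the
formula. \END

For a unit $x$, write $\langle x\rangle$ for the function that is $1$ at
$x$, is $-1$ at $-x$, and is $0$ elsewhere.

\begin{lemma}\label{image}
For units $x$ and $x'$, the function
$\langle x\rangle-(x/x')\langle x'\rangle$ is in the image of $\rho$.
\end{lemma}

\PF The functions $x\mapsto\sum_if(i)f'(i+x)$ with $f,f'\in J$ span $J^2$.
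Since $J/J^2\cong\Z/q$, this ideal consists of the $f\in J$ with
$\sum_i i\,f(i)=0$ in $\Z/q$. If $m$ is an integer with $mx'=x$, it
therefore contains $g^x-mg^{x'}+(m-1)$. Antisymmetrizing this element gives
the required function. \END

\begin{thm}[Theorem B]\label{torsion}
Assume $p\neq3$ if $k=1$. Then $H_{4k}(Q_n)$ maps onto $(\Z/p)^{r(q,k)}$. If
$q=p$, the surjection factors through $H_{4k}(Q_N)$ for
$n\leq N\leq n+p-2$.
\end{thm}

\PF We have $2c+2=4k$ and $n\geq10k-1>4c+3$, so Lemma \ref{lift} applies
with $r=2c$. By that lemma and Lemma \ref{closed}, it is enough to find
$r(q,k)$ tuples $d$ such that the $\xi_d$ are linearly independent on
$h_{4k}(X_n)$.

Suppose first that $k=1$, so that $d=(1)$. By Lemma \ref{image} we can
choose $y$ with $\alpha_1=\langle2\rangle-2\langle1\rangle$. Lemma
\ref{pairing} gives $\xi_d[y]=\pm2(2^{-1}-2)=\mp3$, which is not zero in
$\Z/p$.

Now let $k\geq2$, and put $U=(\Z/q)^\times/\{\pm1\}$. From each free orbit
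of $c$-element subsets of $U$, choose a subset containing $1$, and lift it
to a tuple $d$ with $d_1=1$. By Lemma \ref{image} there is a class $y^d$
with
$$\alpha_1=\langle d_1\rangle-\frac{d_1}{d_2}\langle d_2\rangle,\qquad
\alpha_b=\langle d_b\rangle-\frac{d_b}{d_1}\langle d_1\rangle\quad(b\geq2).$$
Let $d'$ be any one of the chosen tuples, and expand the products in the
formula for $\xi_{d'}[y^d]$. The entries of $ud'$ are distinct in $U$, so
only the terms that use each of
$\langle d_1\rangle,\ldots,\langle d_c\rangle$ once can contribute. There
are two such terms. One takes the first summand of every $\alpha_b$, and the
other takes instead the second summands of $\alpha_1$ and $\alpha_2$. Both
have coefficient $1$. Therefore
$$\xi_{d'}[y^d]=\pm2\sum_uu^{-1}\sum_\tau\prod_b
\langle d_{\tau(b)}\rangle(ud'_b).$$
A unit $u$ contributes only if it carries the subset of $U$ given by $d'$ to
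the subset given by $d$. This forces $d'=d$ and $u=\pm1$. Since $c$ is odd,
each of these two values of $u$ contributes $1$ to the sum. So the matrix
$(\xi_{d'}[y^d])$ is $\pm4$ times the identity, and it is invertible modulo
$p$. \END

\begin{cor}
Fix an odd prime $p$ and an integer $k\geq1$, with $(p,k)\neq(3,1)$. The
groups $H_{4k}(Q_n;\Z_{(p)})$ do not stabilize as $n\to\infty$. If
$k\geq2$, the number of generators they require is unbounded.
\end{cor}

\PF These groups are nonzero for infinitely many $n$ by Theorem
\ref{torsion}, while their direct limit is zero by Theorem \ref{main}. For
$k\geq2$ the numbers $r(q,k)$ tend to infinity as $q$ runs through the
powers of $p$. \END

\end{document}
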